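\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,cite}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ass}[thm]{Assumption}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\OPT}{\mathrm{OPT}}

\begin{document}
\title{An Approximation Scheme for Inventory Control with Correlated Demands via Sample-wise Gradient Descent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we construct a polynomial time approximation scheme for stochastic inventory control with backlogging and arbitrarily correlated demands, a problem for which cost-balancing policies guarantee a factor of two. The demand process is accessed through a simulator, and its law is only assumed to have finite means. We apply projected gradient descent to the ordering policy and evaluate all marginal costs on simulated paths. The main step of the analysis shows that cost balancing, applied to the level sets of the iterate, can replace the projection onto non-anticipative policies. For one facility, with or without capacities, the resulting policy costs at most $1+\epsilon$ times the optimum and needs $(2T\lambda/\epsilon)^{O(1/\epsilon^2)}$ operations, where $T$ is the horizon and $\lambda$ is the ratio of the largest to the smallest cost rate. The result extends to capacitated serial and assembly systems of any size and with any lead times, provided that the ratio of the upstream holding rates to the backlogging rate is bounded.
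\end{abstract}

\section{Introduction}

Deciding how much to order in the face of uncertain demand is one of the oldest problems of stochastic control. In practice, demands in different periods are dependent, and forecasts are revised as information arrives. The structure of optimal policies is understood for many systems \cite{CS,Rosling}, but computing them is difficult, because the state of the dynamic program contains everything that has been learned about future demand. Capacities in a multi-echelon system cause a second difficulty, even for independent demands. Optimal policies are then known only in special cases \cite{PK,JM}, and the guarantees that we know for general systems are asymptotic \cite{HJN}.

For one facility with independent demands, the optimum can be approximated to any relative accuracy in polynomial time \cite{LRS,Halman,CSL}. For correlated demands, the leading approach is cost balancing, introduced by Levi, P\'al, Roundy and Shmoys \cite{LPRS}. Each order is charged with the costs that it makes unavoidable, and its size is chosen so that the expected holding and backlogging charges agree. This policy costs at most twice the optimum. The same factor holds with capacities \cite{LRST} and for a look-ahead policy \cite{Truong}, and factors between two and three hold for uncapacitated serial systems \cite{LRTW}. The factor $e/(e-1)$ is known for a stopping problem closely related to ordering a single unit \cite{MT}. To our knowledge, it has remained open whether the factor $1+\epsilon$ can be reached in polynomial time, even for one facility without capacities.

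General methods for multistage problems do not answer this question. Conditional sampling and nested stochastic approximation need work exponential in the horizon \cite{SS,LZ}. The recent polynomial bound for dual dynamic programming \cite{Leclere} concerns independent noise and a fixed state dimension. Closest to our work are the optimal stopping algorithm of Goldberg and Chen \cite{GC} and the gradient methods of Zhang and Jaillet \cite{ZJ} and of Cetin, Chen and Goldberg \cite{CCG}. The last two run a bounded number of iterations on the whole policy, and evaluate an iterate recursively at the histories where it is needed. Their error is $\epsilon T$ after the data have been normalized. An additive error of this kind gives no approximation ratio here, since the optimal cost can be arbitrarily small compared with the size of the demands.

In this work, we start from the sample-wise back-propagation method that Archibald, Bao, Cao and Sun \cite{ABCS} analyzed for stochastic neural networks. Their idea is that projected gradient descent does not need the solution of the adjoint equation on the state space. It is enough to compute the adjoint on simulated paths, called pseudo data, and to analyze the iteration conditionally on a $\sigma$-algebra that includes the randomness of the algorithm. The controls in \cite{ABCS} are deterministic, so the projection is easy. Our controls are non-anticipative policies whose decisions are linked by constraints, and the projection is itself a stochastic control problem.

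Our main contribution is a substitute for this projection. We represent an iterate by distribution functions, in a norm whose square scales like the inventory cost. We then apply one pass of cost balancing to each level set of the iterate, with marginal costs computed on pseudo data. We prove that this operation returns admissible policies and, up to a small sampling error, does not increase the distance to any admissible policy. All errors are proportional to the optimal cost, so the number of iterations is independent of the horizon and of the demand distribution. For $n$ facilities and $T$ periods, we obtain a policy of cost at most $(1+\epsilon)\OPT$ with
$$
(2nT\lambda\kappa/\epsilon)^{O(\kappa^2/\epsilon^2)}
$$
simulator calls and arithmetic operations. Here $\lambda$ is a ratio of cost rates. The number $\kappa$ equals $1$ for one facility, and we may take $\kappa=2$ in any system where backlogging a unit is at least as expensive as holding a finished one. Lead times are arbitrary, and capacities may be random. Polynomial dependence on $\lambda$ is unavoidable for a method based on sampling. We do not obtain a fully polynomial scheme, and we do not treat setup costs or lost sales. The exponent is large, so the result is about complexity rather than practical speed.

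Several ingredients come from earlier work. The charges in our balancing pass extend those of \cite{LPRS,LRST}, and the recursive evaluation of iterates follows \cite{GC,ZJ,CCG}. Sample path derivatives were used to tune base-stock levels in \cite{GT}. The passage to level sets is related to the single-unit decomposition \cite{MuTs} and is standard in submodular minimization \cite{Bach}. Inexact projections built from approximation algorithms appear in \cite{KKL}, and our treatment of the sampling error is a leave-one-out argument in the spirit of \cite{BE}. We were also guided by the use of repeated maximal matchings to find a nearly maximum matching \cite{ALT}.

The paper has three further sections. Section \ref{Method} formulates the problem and describes the algorithm. Section \ref{Analysis} proves the convergence theorems. Section \ref{Examples} applies them to three examples.

\section{A sample-wise balancing method for inventory control}\label{Method}

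In this section, we write the inventory problem as a stochastic control problem with difference constraints. We then define the balancing pass and the gradient iteration.

\subsection{Stochastic optimal control formulation for inventory systems}\label{Model}

Consider $n$ facilities arranged in a rooted tree. The root $v=1$ serves the customers, and every other facility $v$ supplies one facility $v^+$. A unit ordered by a facility consumes one unit from each of its suppliers, and the leaves buy from outside. This is an assembly system. It is a serial system if the tree is a path. An order placed by $v$ in period $t$ arrives in period $t+L_v$, and it cannot exceed a capacity $U_{v,t}\in[0,\infty]$ that is known when the order is placed. Unmet demand is backlogged.

Let $D_t$ be the total demand of periods $1,\dots,t$. Let $X_{v,t}$ be the number of units that have reached $v$ by period $t$, including the initial stock at or downstream of $v$. The initial data $X_{v,0}\le\dots\le X_{v,L_v}$ are given and satisfy $X_{v^+,L_{v^+}}\le X_{v,0}$. For $t\ge1$, as long as the time indices do not exceed $T$, we require
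\begin{equation}\label{physical}
0\le X_{v,t+L_v}-X_{v,t+L_v-1}\le U_{v,t},\qquad X_{v^+,\,t+L_{v^+}}\le X_{v,t}\quad(v\ne1).
\end{equation}
With echelon holding rates $h_{v,t}$ and backlogging rates $p_t$, the cost of period $t$ is
\begin{equation}\label{periodcost}
\sum_{v=1}^n h_{v,t}\big(X_{v,t}-\min\{X_{1,t},D_t\}\big)+p_t\,(D_t-X_{1,t})^+ .
\end{equation}

We list the $N=nT$ variables in the order in which they are decided and work with the following more general problem. Let $\xi=(\xi_1,\dots,\xi_{N+1})$ be a process with values in standard Borel spaces. The decision $X_j\in\R$ is taken after $\xi_1,\dots,\xi_j$ have been observed. With the convention $X_0=0$, the vector of decisions must lie in
\begin{equation}\label{constraints}
\K=\{X\in\R^N:\ X_j-X_i\le c_{ij}\ \text{ for }0\le i,j\le N\},\qquad c_{ij}\in\R\cup\{+\infty\}.
\end{equation}
We always take the constraints in tight form, that is, $c_{ij}=\sup_{X\in\K}(X_j-X_i)$. A shortest path computation produces this form in $O(N^3)$ operations. It satisfies
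\begin{equation}\label{triangle}
c_{ii}=0,\qquad c_{ik}\le c_{ij}+c_{jk}.
\end{equation}
The set $\{1,\dots,N\}$ is divided into fixed groups $I_1,\dots,I_T$, and $I_t$ has a distinguished element $\pi(t)$. In the inventory problem, $I_t$ corresponds to $X_{1,t},\dots,X_{n,t}$, and $\pi(t)$ to $X_{1,t}$. The cost on one path is the convex function
\begin{equation}\label{cost}
F(X)=\sum_{t=1}^T\Big[\sum_{j\in I_t}h_j\big(X_j-\min\{X_{\pi(t)},D_t\}\big)+p_t\big(D_t-X_{\pi(t)}\big)^+\Big].
\end{equation}
All of $c_{ij}$, $h_j$, $p_t$ and $D_t$ may be functions of $\xi$. We write $H_t=\sum_{j\in I_t\setminus\{\pi(t)\}}h_j$.

A policy is \emph{admissible} if $X\in\K$ almost surely and each $X_j$ is a function of $\xi_1,\dots,\xi_j$ and of random seeds independent of $\xi$. The goal is to approximate
$$
\OPT=\inf\{J(X):X\text{ admissible}\},\qquad J(X)=\E[F(X)].
$$
By fixing the seeds, we see that the infimum may be restricted to policies that do not use them.

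\subsection{Sample-wise schemes for balancing and gradient descent}\label{Algorithm}

For $j\in I_t$, define the marginal cost
$$
f_j(x)=\begin{cases}-(p_t+H_t),& j=\pi(t)\text{ and }x\le D_t,\\ h_j,&\text{otherwise}.\end{cases}
$$
Since $-\min\{a,D_t\}=-D_t+(D_t-a)^+$, we have $F(X)=\sum_t\sum_{j\in I_t}\int_{D_t}^{X_j}f_j(x)dx$. Put $w_j=|f_j|$ and $(\nabla F)_j=\operatorname{sign}f_j$. For families $y=(y_j)$ and $z=(z_j)$ of functions on $\R$, let
$$
\langle y,z\rangle=\sum_{j=1}^N\int_\R w_j(x)y_j(x)z_j(x)\,dx,\qquad \|y\|^2=\langle y,y\rangle .
$$
This inner product depends on the path. We define $z^X_j(x)=\one\{x\le X_j\}$, and $z^D_j(x)=\one\{x\le D_t\}$ for $j\in I_t$. Then
\begin{equation}\label{lifted}
F(X)=\langle\nabla F,\ z^X-z^D\rangle .
\end{equation}

An \emph{augmented process} is a process $\zeta=(\zeta_1,\dots,\zeta_{N+1})$ in which $\zeta_j$ contains $\xi_j$ and is a function of $\xi_1,\dots,\xi_j$ and of seeds independent of $\xi$. A \emph{profile} is a family of step functions $y_j:\R\to[0,1]$, determined by the whole path of $\zeta$, which equal $1$ on $(-\infty,-R)$ and $0$ on $(R,\infty)$ for some integrable function $R\geq0$ of the path. A profile may depend on the future, and it need not be monotone in $x$.

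We first define the \emph{balancing pass}. It takes a profile $\chi$ with values in $\{0,1\}$ and builds a policy $X$ for which $z^X$ imitates $\chi$. Suppose that $X_0,\dots,X_{j-1}$ have been chosen. They confine $X_i$ to the interval with endpoints
\begin{equation}\label{bounds}
l_i=\max_{0\le k<j}(X_k-c_{ik}),\qquad u_i=\min_{0\le k<j}(X_k+c_{ki}).
\end{equation}
The choice $X_j=a$ further forces $z^X_i(x)=1$ for $x\le a-c_{ij}$ and $z^X_i(x)=0$ for $x>a+c_{ji}$. We propagate the resulting disagreements with $\chi$ back to step $j$ along the path, and obtain
\begin{equation}\label{adjoint}
\begin{aligned}
Y^+(s)&=\sum_{i\ge j,\ c_{ij}<\infty}\big[w_i\,(1-\chi_i)\,\one_{(l_i,\infty)}\big](s-c_{ij}),\\
Y^-(s)&=\sum_{i\ge j,\ c_{ji}<\infty}\big[w_i\,\chi_i\,\one_{(-\infty,u_i]}\big](s+c_{ji}).
\end{aligned}
\end{equation}
These are our sample-wise adjoints. The imbalance of the decision $a$ on this path is
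\begin{equation}\label{imbalance}
\phi(a)=\int_{-\infty}^aY^+(s)ds-\int_a^\infty Y^-(s)ds .
\end{equation}
Classical balancing would use the conditional expectations of $Y^\pm$. As in \cite{ABCS}, we use pseudo data instead. With fresh seeds, we draw $B$ independent paths $\zeta^{(1)},\dots,\zeta^{(B)}$ from the law of $\zeta$ given $\zeta_1,\dots,\zeta_j$. On the $b$-th path we evaluate \eqref{bounds}--\eqref{imbalance}, using the actual decisions $X_0,\dots,X_{j-1}$, and call the result $\phi^b$. The decision $X_j$ is defined by
\begin{equation}\label{balance}
\sum_{b=1}^B\phi^b(X_j)=0,\qquad l_j\le X_j\le u_j .
\end{equation}

Now we define the iteration. Let $\kappa\geq1$ and $M>2\kappa$ be integers, and put $\gamma=\kappa/M$. Start from $\zeta^0=\xi$ and $y^0=z^D$. For $k=1,\dots,K$, carry out two steps.

\emph{Projection step.} For $m=1,\dots,M$, let $X^{k,m}$ be the output of the balancing pass for the process $\zeta^{k-1}$ and the profile $\one\{y^{k-1}\ge m/M\}$. Each pass has its own seeds. Set
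\begin{equation}\label{projection}
z^k=\frac1M\sum_{m=1}^Mz^{X^{k,m}},\qquad \zeta^k_j=\big(\zeta^{k-1}_j,X^{k,1}_j,\dots,X^{k,M}_j\big)\quad(j\le N),\qquad\zeta^k_{N+1}=\xi_{N+1}.
\end{equation}

\emph{Gradient step.} Let $r=|z^k-z^D|$. For $j\in I_t$, define the truncated sample-wise gradient
\begin{equation}\label{gradient}
G^k_j(x)=\begin{cases}(\nabla F)_j(x)\,\one\{r_j(x)>\gamma\},&x>D_t,\\ (\nabla F)_j(x)\,\one\{r_{\pi(t)}(x)>\gamma\},&x\le D_t,\end{cases}
\end{equation}
and set
\begin{equation}\label{SGD}
y^k=\operatorname{clip}\big(z^k-G^k/M\big),\qquad \operatorname{clip}(a)=\min\{1,\max\{0,a\}\}.
\end{equation}
All values of $y^k$ and $z^k$ are multiples of $1/M$.

Finally, let $\bar X^k_j$ be the mean of $X^{k,1}_j,\dots,X^{k,M}_j$ after the $\kappa$ largest and the $\kappa$ smallest values have been removed. The policy that we use is
\begin{equation}\label{output}
\hat X=\frac{\sum_{k=1}^Kq^k\bar X^k}{\sum_{k=1}^Kq^k},\qquad q=\frac{K}{K+1}.
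\end{equation}

\section{Convergence Analysis}\label{Analysis}

In this section, we analyze the scheme \eqref{balance}--\eqref{output} under the following assumption.

\begin{ass}\label{A}
\begin{itemize}
\item[(a)] The set $\K$ is nonempty, and $X_{\pi(t)}\le X_j$ for all $X\in\K$ and $j\in I_t$.
\item[(b)] Each $c_{ij}$ is a function of $\xi_1,\dots,\xi_{\max\{i,j\}}$.
\item[(c)] The variables $D_t$ and $C:=\max\{|c_{ij}|:c_{ij}<\infty\}$ are integrable.
\item[(d)] There are known constants $\underline w>0$ and $\lambda\ge1$, and a known integer $\kappa\ge1$, such that every $h_j$ and every $p_t+H_t$ lies in $[\underline w,\lambda\underline w]$, and $p_t+H_t\le\kappa p_t$.
\item[(e)] Given $\xi_1,\dots,\xi_j$, a simulator returns an independent path from the conditional law of $\xi$, together with the values of $c$, $h$, $p$ and $D$ on that path.
\end{itemize}
\end{ass}

We verify (a)--(c) for inventory systems in Section \ref{Examples}. Work is measured in simulator calls, arithmetic operations and comparisons. Throughout, $X^*$ is an admissible policy with finite cost that uses no seeds. We write
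$$
z^*=z^{X^*},\qquad \delta=\frac{2N\lambda}{B+1}.
$$

\subsection{Preliminaries}

We first check that the algorithm is well defined.

\begin{prop}\label{welldefined}
For every augmented process and every profile $\chi$ with values in $\{0,1\}$, equation \eqref{balance} has a unique solution at each step. The resulting policy is admissible and integrable. At step $j$, the endpoints $l_j$ and $u_j$ are the same on the actual path and on all pseudo paths, and on each of these paths
\begin{equation}\label{slopes}
Y^++Y^-\le2N\lambda\underline w\ \text{ on }\R,\qquad Y^++Y^-\ge\underline w\ \text{ on }(l_j,u_j].
\end{equation}
\end{prop}

\begin{proof}
Suppose that $X_0,\dots,X_{j-1}$ are integrable and satisfy the constraints among themselves. By Assumption \ref{A}(b), all the paths share the values of $l_j$ and $u_j$. For $k,k'<j$ we have $X_k-X_{k'}\le c_{k'k}\le c_{k'j}+c_{jk}$, and hence $l_j\le u_j$.

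The first bound in \eqref{slopes} follows by counting terms. The second holds because the two terms with $i=j$ in \eqref{adjoint} add up to $w_j(s)$ on $(l_j,u_j]$.

By \eqref{triangle}, we have $l_j\le l_i+c_{ij}$ when $c_{ij}$ is finite, and $u_i\le u_j+c_{ji}$ when $c_{ji}$ is finite. Thus $Y^+(s)=0$ for $s\le l_j$, and $Y^-(s)=0$ for $s>u_j$. Moreover, $Y^+(s)=0$ for $s<-(R+C)$, and $Y^-(s)=0$ for $s>R+C$. Therefore $\phi$ is finite and continuous, has slope at least $\underline w$ between $l_j$ and $u_j$, and satisfies $\phi(l_j)\le0\le\phi(u_j)$, with limits taken at infinite endpoints. So any nonempty sum of such functions has exactly one zero in this interval. The bounds $l_j\le X_j\le u_j$ are precisely the constraints between $X_j$ and the earlier decisions.

Let $\bar R$ be the largest value of $R+C$ over the actual path and the $B$ pseudo paths. It is integrable, since every pseudo path has the law of $\zeta$. If $\max\{l_j,\bar R\}<a\le u_j$, then $\phi(a)>0$ on every path. Similarly, $\phi(a)<0$ if $l_j\le a<\min\{u_j,-\bar R\}$. Hence
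\begin{equation}\label{integrable}
|X_j|\le\max_{k<j}|X_k|+\bar R,
\end{equation}
which completes the induction.
\end{proof}

It follows by induction on $k$ that $\zeta^k$ is an augmented process and that $y^k$ is a profile of $\zeta^k$. The next proposition shows that the pseudo data can be generated.

\begin{prop}\label{work}
The decisions $\hat X_1,\dots,\hat X_N$ can be computed online with at most $(1+NMB)^K$ simulator calls. The number of other operations is at most $(1+NMB)^K$ times a fixed polynomial in $N$, $M$, $B$ and $K$.
\end{prop}

\begin{proof}
We construct a simulator for $\zeta^k$ from one for $\zeta^{k-1}$. Given $\zeta^k_1,\dots,\zeta^k_j$, first draw a path of $\zeta^{k-1}$ conditionally on its first $j$ entries. Then continue the $M$ passes of iteration $k$ along that path, from step $j+1$ to step $N$, with fresh seeds.

This procedure has the correct law. The decisions of iteration $k$ up to step $j$ are functions of $\zeta^{k-1}_1,\dots,\zeta^{k-1}_j$ and of seeds independent of $\zeta^{k-1}$. Conditioning on them therefore does not change the conditional law of $\zeta^{k-1}$. The later steps of a pass depend on its earlier seeds only through its earlier decisions.

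One call for $\zeta^k$ makes at most $1+NMB$ calls for $\zeta^{k-1}$. On a returned path, each $y^{k-1}_i$ is an explicit step function with at most $2M+1$ jumps. Thus the sum in \eqref{balance} is piecewise linear with $O(NMB)$ breakpoints, and its zero is found by sorting them.

On the actual path, after observing $\xi_j$, we compute $\zeta^1_j,\dots,\zeta^K_j$ in this order and then $\hat X_j$. The total number of calls to the simulator of $\xi$ is at most $\sum_{k=1}^KNMB(1+NMB)^{k-1}\le(1+NMB)^K$. The same bound holds for the number of calls at each of the other levels, and each call involves polynomial additional work.
\end{proof}

We also need to write the cost as a sum of nonnegative terms.

\begin{lem}\label{representation}
Let $z$ be an average of finitely many families $z^X$ with $X\in\K$, and let $r=|z-z^D|$. Then $r_j(x)\le r_{\pi(t)}(x)$ for $j\in I_t$ and $x\le D_t$, and
\begin{equation}\label{terms}
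\langle\nabla F,z-z^D\rangle=\sum_{t=1}^T\bigg\{\sum_{j\in I_t}\int_{D_t}^\infty h_jr_j\,dx+\int_{-\infty}^{D_t}\Big[p_tr_{\pi(t)}+\sum_{j\in I_t}h_j\big(r_{\pi(t)}-r_j\big)\Big]dx\bigg\}.
\end{equation}
Moreover, for every $X\in\K$,
\begin{equation}\label{initial}
\|z^X-z^D\|^2\le2\kappa F(X).
\end{equation}
\end{lem}

\begin{proof}
For $j\in I_t$, the difference $z_j-z_j^D$ equals $r_j$ when $x>D_t$ and $-r_j$ when $x\le D_t$. Inserting the definition of $f_j$ gives \eqref{terms}. Assumption \ref{A}(a) gives $z_j\ge z_{\pi(t)}$, which is the asserted inequality for $r$.

For $z=z^X$ we have $r^2=r$. The part of $\|z^X-z^D\|^2$ with $x>D_t$ equals the corresponding part of \eqref{terms}. For $x\le D_t$, the group $I_t$ contributes at most $(p_t+2H_t)r_{\pi(t)}\le2\kappa p_tr_{\pi(t)}$ to the integrand. Now \eqref{initial} follows from \eqref{lifted}.
\end{proof}

In particular, $X^*$ is integrable, and all the expectations below are finite.

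\subsection{Convergence analysis: continuous decisions}

The following lemma is the central estimate. Note that the pass does not depend on the parameter $\theta$.

\begin{lem}\label{pass}
Let $X$ be the output of the balancing pass for $\chi$, and let $g=z^X-\chi$. For every constant $\theta\in[0,1]$,
\begin{equation}\label{key}
\E\langle g,z^*-\theta\rangle\ge-\delta\,\E\|g\|^2 .
\end{equation}
If $\delta\le1/4$, then also
\begin{equation}\label{four}
\E\|g\|^2\le4\,\E\|\chi-z^*\|^2 .
\end{equation}
\end{lem}

\begin{proof}
We divide the pairs $(i,x)$ according to the step at which $z^X_i(x)$ becomes determined. Step $0$ receives the pairs with $x\le-c_{i0}$ or $x>c_{0i}$. With the notation \eqref{bounds}, step $j\ge1$ receives the pairs with $i\ge j$ and
\begin{equation}\label{pairs}
l_i<x\le X_j-c_{ij}\qquad\text{or}\qquad X_j+c_{ji}<x\le u_i .
\end{equation}
The intervals that confine $X_i$ are nested and shrink to $\{X_i\}$ at step $i$. Hence every pair belongs to exactly one step.

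On the pairs of step $0$, we have either $z^X=z^*=1$ and $g\ge0$, or $z^X=z^*=0$ and $g\le0$. Their contribution to $\langle g,z^*-\theta\rangle$ is nonnegative.

Fix $j\ge1$. We have $g=1-\chi$ on the first set in \eqref{pairs} and $g=-\chi$ on the second. Substituting $s=x+c_{ij}$ and $s=x-c_{ji}$, respectively, we see that step $j$ contributes
\begin{equation}\label{Vj}
V_j=\int_{-\infty}^{X_j}Y^+ds+\int_{X_j}^\infty Y^-ds\ \ge\ |\phi(X_j)|
\end{equation}
to $\|g\|^2$. Since $X^*\in\K$,
$$
z^*_i(s-c_{ij})\ \ge\ z^*_j(s)\ \ge\ z^*_i(s+c_{ji}).
$$
Let $\psi(s)=z^*_j(s)-\theta$. The contribution of step $j$ to $\langle g,z^*-\theta\rangle$ is therefore at least $\Gamma(X_j)$, where
$$
\Gamma(a)=\int_{-\infty}^aY^+\psi\,ds-\int_a^\infty Y^-\psi\,ds .
$$
The function $\psi$ is nonincreasing and $Y^\pm\ge0$, so
\begin{equation}\label{monotone}
\Gamma(a)\ge\psi(a)\phi(a)\qquad\text{for all }a .
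\end{equation}
Since $|\psi|\le1$, the bound \eqref{slopes} shows that $\Gamma$ is Lipschitz with constant $2N\lambda\underline w$.

Now we compare the actual path $\zeta^{(0)}:=\zeta$ with the pseudo data. Let $\mathcal G_j$ be generated by $\zeta_1,\dots,\zeta_j$ and by the seeds that this pass used before step $j$. These seeds are independent of $\zeta$. Hence, given $\mathcal G_j$, the paths $\zeta^{(0)},\dots,\zeta^{(B)}$ are independent and identically distributed. The decisions $X_0,\dots,X_{j-1}$ are $\mathcal G_j$-measurable. So is $\psi$, because $X^*$ is non-anticipative.

Write $\phi^b$ and $\Gamma^b$ for the functions computed on $\zeta^{(b)}$, and let $\bar a$ be the zero of $\sum_{b=0}^B\phi^b$ between $l_j$ and $u_j$. It satisfies the bound \eqref{integrable}, so each $\Gamma^b(\bar a)$ is integrable. Since $\bar a$ is a symmetric function of the $B+1$ paths, \eqref{monotone} gives
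$$
\E\,\Gamma^0(\bar a)=\frac1{B+1}\E\sum_{b=0}^B\Gamma^b(\bar a)\ge\frac1{B+1}\E\Big[\psi(\bar a)\sum_{b=0}^B\phi^b(\bar a)\Big]=0 .
$$
By \eqref{balance}, the sum $\sum_{b=0}^B\phi^b$ equals $\phi^0(X_j)$ at the point $X_j$. Its slope between $l_j$ and $u_j$ is at least $(B+1)\underline w$. Together with \eqref{Vj}, this gives
$$
|X_j-\bar a|\le\frac{V_j}{(B+1)\underline w}.
$$
The Lipschitz bound now yields $\E\,\Gamma^0(X_j)\ge-\delta\,\E V_j$. We sum over $j$ and use $\sum_jV_j\le\|g\|^2$ to obtain \eqref{key}.

For the second claim, note that $g(\chi-\frac12)=-\frac12g^2$ and $g(z^*-\chi)\le(z^*-\chi)^2$ pointwise. Thus \eqref{key} with $\theta=\frac12$ gives $(\frac12-\delta)\E\|g\|^2\le\E\|\chi-z^*\|^2$.
\end{proof}

With $\theta=\frac12$ and $\delta\to0$, the last inequality recovers the factor two of cost balancing. By using a different $\theta$ for each level set, we obtain the property of a projection that gradient descent needs.

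\begin{lem}\label{nonexpansive}
If $\delta\le1/4$, then for $k=1,\dots,K$,
$$
\E\|z^k-z^*\|^2\le(1+8\delta M)\,\E\|y^{k-1}-z^*\|^2 .
$$
\end{lem}

\begin{proof}
Write $y=y^{k-1}$ and $z=z^k$, and let
$$
\chi^m=\one\{y\ge m/M\},\qquad g^m=z^{X^{k,m}}-\chi^m,\qquad\theta_m=\frac{m-1/2}{M}.
$$
Fix a pair $(j,x)$. For an integer $0\le a\le M$ we have $\frac1M\sum_{m\le a}\theta_m=\frac12(a/M)^2$. The value $\chi^m$ is $1$ exactly for $m\le My$. The value $z^{X^{k,m}}$ is $1$ for some set of $Mz$ indices $m$. Since $\theta_m$ increases with $m$,
$$
\frac1M\sum_m\theta_m\chi^m=\frac{y^2}2,\qquad\frac1M\sum_m\theta_mz^{X^{k,m}}\ge\frac{z^2}2 .
$$
It follows that
$$
\frac1M\sum_mg^m(z^*-\theta_m)\le(z-y)z^*-\frac{z^2}2+\frac{y^2}2=\frac12(y-z^*)^2-\frac12(z-z^*)^2 .
$$
We multiply by $w_j(x)$, integrate, sum over $j$ and take expectations. Lemma \ref{pass} then gives
$$
\E\|z-z^*\|^2-\E\|y-z^*\|^2\le\frac{2\delta}M\sum_m\E\|g^m\|^2\le\frac{8\delta}M\sum_m\E\|\chi^m-z^*\|^2 .
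$$
Finally, $z^*\in\{0,1\}$ and $y$ is a multiple of $1/M$, so pointwise
$$
\frac1M\sum_m(\chi^m-z^*)^2=|y-z^*|\le M(y-z^*)^2 .
$$
This proves the lemma.
\end{proof}

The estimate for the gradient step holds on each path.

\begin{lem}\label{descent}
For $k=1,\dots,K$, the policy $\bar X^k$ is admissible, and almost surely
$$
\|y^k-z^*\|^2\le\|z^k-z^*\|^2-\frac2M\Big[(1-2\gamma)F(\bar X^k)-F(X^*)\Big].
$$
\end{lem}

\begin{proof}
We omit the index $k$. Let $X^{(m)}_j$ be the $m$-th largest of $X^1_j,\dots,X^M_j$. The inequalities $X^m_j\le X^m_i+c_{ij}$ for all $m$ imply $X^{(m)}_j\le X^{(m)}_i+c_{ij}$. So each $X^{(m)}$ is admissible, and so is their average $\bar X$ over $\kappa<m\le M-\kappa$.

Since $z^{X^{(m)}}=\one\{Mz\ge m\}$, the average of $z^{X^{(m)}}$ over this range is $\sigma(z)$, where
$$
\sigma(a)=\operatorname{clip}\Big(\frac{a-\gamma}{1-2\gamma}\Big).
$$
The convexity of $F$ and \eqref{lifted} give
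\begin{equation}\label{trimmed}
F(\bar X)\le\langle\nabla F,\sigma(z)-z^D\rangle .
\end{equation}
As $\sigma(1-a)=1-\sigma(a)$, the right-hand side is the expression \eqref{terms} with $r$ replaced by $\sigma(r)$.

By \eqref{gradient}, replacing $\nabla F$ by $G$ in \eqref{terms} multiplies the first integrand by $\one\{r_j>\gamma\}$ and the second by $\one\{r_{\pi(t)}>\gamma\}$. The integrands in \eqref{terms} are also nonnegative when they are formed with $z^*$. Hence
\begin{equation}\label{comparator}
\langle G,z^*-z^D\rangle\le F(X^*).
\end{equation}
In $\|G\|^2$, the same two indicators have the weights $h_j$ and $p_t+2H_t$. We have $h_j/(2M)\le\gamma h_j$ and $(p_t+2H_t)/(2M)\le\gamma p_t$. Therefore,
\begin{align*}
\langle G,z-z^D\rangle-\frac{\|G\|^2}{2M}\ge\sum_t\bigg\{&\sum_{j\in I_t}\int_{D_t}^\infty h_j(r_j-\gamma)^+dx\\
&+\int_{-\infty}^{D_t}\Big[p_t(r_{\pi(t)}-\gamma)^++\one\{r_{\pi(t)}>\gamma\}\sum_{j\in I_t}h_j(r_{\pi(t)}-r_j)\Big]dx\bigg\}.
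\end{align*}
For $0\le a'\le a\le1$, the definition of $\sigma$ gives
$$
(a-\gamma)^+\ge(1-2\gamma)\sigma(a),\qquad\one\{a>\gamma\}(a-a')\ge(1-2\gamma)\big(\sigma(a)-\sigma(a')\big).
$$
Combining these bounds with \eqref{trimmed} and \eqref{comparator}, we obtain
$$
\langle G,z-z^*\rangle-\frac{\|G\|^2}{2M}\ge(1-2\gamma)F(\bar X)-F(X^*).
$$
Clipping does not increase the distance to $z^*$, so $\|y-z^*\|^2\le\|z-G/M-z^*\|^2$. Expanding the square completes the proof.
\end{proof}

We can now prove the main result.

\begin{thm}\label{main}
Let Assumption \ref{A} hold and let $0<\epsilon\le1$. Choose
$$
M=\lceil6\kappa/\epsilon\rceil,\qquad K=M^2,\qquad B=\lceil16N\lambda M^3\rceil .
$$
Then the policy $\hat X$ in \eqref{output} is admissible and satisfies
$$
J(\hat X)\le(1+\epsilon)\,\OPT .
$$
All its decisions are computed online with $(2N\lambda\kappa/\epsilon)^{O(\kappa^2/\epsilon^2)}$ simulator calls and operations, where the implied constant is absolute.
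\end{thm}

\begin{proof}
The choice of $B$ gives $8\delta M\le1/K$. In particular, $\delta\le1/4$ and $1+8\delta M\le1/q$. Let $e_k=\E\|y^k-z^*\|^2$. Lemmas \ref{nonexpansive} and \ref{descent} give
$$
e_k\le q^{-1}e_{k-1}-\frac2M\Big[(1-2\gamma)J(\bar X^k)-J(X^*)\Big].
$$
We multiply by $q^k$ and sum over $k$. Since $e_K\ge0$, and $e_0\le2\kappa J(X^*)$ by \eqref{initial},
$$
\sum_{k=1}^Kq^k\Big[(1-2\gamma)J(\bar X^k)-J(X^*)\Big]\le\kappa M\,J(X^*).
$$
We have $\sum_{k=1}^Kq^k=K(1-q^K)\ge K/2$. The set $\K$ and the function $F$ are convex, so $\hat X$ is admissible and
$$
(1-2\gamma)J(\hat X)\le\Big(1+\frac{2\kappa M}K\Big)J(X^*)=(1+2\gamma)J(X^*).
$$
Now $2\gamma\le\epsilon/3$, and $(1+\epsilon/3)/(1-\epsilon/3)\le1+\epsilon$. The algorithm does not depend on $X^*$, so we may take the infimum over $X^*$. The bound on the work follows from Proposition \ref{work}.
\end{proof}

\subsection{Convergence analysis for integer decisions}

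When goods are indivisible, the set of admissible policies is not convex. A standard rounding with one common threshold handles this case without loss.

\begin{thm}\label{integer}
In the setting of Theorem \ref{main}, suppose that all $D_t$ and all finite $c_{ij}$ are integers. Let $\Theta$ be uniform on $[0,1)$ and independent of everything else. Then $\tilde X_j=\lfloor\hat X_j+\Theta\rfloor$ defines an admissible integer policy with $J(\tilde X)\le(1+\epsilon)\OPT$.
\end{thm}

\begin{proof}
We have $\tilde X_0=0$. For an integer $c_{ij}$, the inequality $\hat X_j\le\hat X_i+c_{ij}$ implies $\tilde X_j\le\tilde X_i+c_{ij}$. Hence $\tilde X$ is admissible. Given $\xi$ and $\hat X$, the variable $\tilde X_j$ lies in $\{\lfloor\hat X_j\rfloor,\lfloor\hat X_j\rfloor+1\}$ and has mean $\hat X_j$. The cost $F$ is a sum of the functions $X_j\mapsto\int_{D_t}^{X_j}f_j(x)dx$, each of which is affine between consecutive integers. Therefore $J(\tilde X)=J(\hat X)$.
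\end{proof}

\section{Examples}\label{Examples}

In this section, we apply the theorems to a single facility, to multi-echelon systems, and to an online covering problem. We use the following observation to check Assumption \ref{A}(b). Suppose that $\K$ is given by difference constraints, not necessarily tight, each of which is known when the later of its two variables is chosen. Suppose also that any $X_1,\dots,X_j$ satisfying the constraints among $X_0,\dots,X_j$ can be completed to a point of $\K$. Then the projection of $\K$ on the first $j$ coordinates is determined by $\xi_1,\dots,\xi_j$. The same is therefore true of the tight constants with indices at most $j$.

\subsection{Example 1}

Consider one facility with lead time $L$ and no initial stock. Suppose that the demands are nonnegative and integrable, and that each capacity is either infinite or integrable. This covers the uncapacitated model of \cite{LPRS} and the capacitated model of \cite{LRST}, with positive cost rates. Every group has one element, so $H_t=0$ and $\kappa=1$. Any partial plan can be completed by ordering nothing, so Assumption \ref{A}(a)--(c) holds. The same is true with any initial stock. Theorem \ref{main} gives a policy of cost at most $(1+\epsilon)\OPT$ with work
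$$
(2T\lambda/\epsilon)^{O(1/\epsilon^2)} .
$$
This bound does not depend on the lead time, the capacities, the size of the demands or the dimension of the forecasts. Theorem \ref{integer} gives integer orders for integer data.

Linear ordering costs are handled by the usual transformation, as in \cite{LPRS}. Let $a_t\ge0$ be a deterministic unit price in period $t$, and put $a_{T-L+1}=0$. With no initial stock,
$$
\sum_{t=1}^{T-L}a_t(X_{1,t+L}-X_{1,t+L-1})=\sum_{t=1}^{T-L}(a_t-a_{t+1})(X_{1,t+L}-D_{t+L})+\sum_{t=1}^{T-L}(a_t-a_{t+1})D_{t+L}.
$$
The last sum does not depend on the policy, and summation by parts shows that it is nonnegative. So the guarantee persists if the modified rates $h_{1,t+L}+a_t-a_{t+1}$ and $p_{t+L}-a_t+a_{t+1}$ are positive and $\lambda$ is computed from them.

The dependence on $\lambda$ cannot be removed, as is familiar from the newsvendor problem \cite{CSL}. Take one period with $L=0$, holding rate $1$ and backlogging rate $\lambda$. Consider an algorithm that uses at most $S\geq1$ samples and has ratio at most $2$ for every demand law. If $D_1=0$ almost surely, then $\OPT=0$, so the algorithm must order nothing when all its samples vanish. Now let $D_1=1$ with probability $1/(2S)$ and $D_1=0$ otherwise. All samples vanish with probability at least $1/2$, so the expected cost is at least $\lambda/(4S)$. Since $\OPT\le1$, we get $S\ge\lambda/8$.

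\subsection{Example 2}

Consider the assembly system \eqref{physical}--\eqref{periodcost} with positive cost rates, under the same integrability conditions. We list the variables fixed by the initial data first. We then list the orders period by period, with each supplier before the facility that it supplies.

Every constraint is known when its later variable is chosen. Ordering nothing is always feasible, because
$$
X_{v^+,\,t+L_{v^+}-1}\le X_{v,t-1}\le X_{v,t}.
$$
This gives Assumption \ref{A}(b) and shows that $\K$ is nonempty. The constraints and the conditions on the initial data imply $X_{v^+,t}\le X_{v,t}$. Hence $X_{1,t}\le X_{v,t}$, which is (a). Each finite $c_{ij}$ is the length of a simple path in the constraint graph. It is therefore a sum of finitely many capacities and signed initial data, which gives (c).

Here $H_t=\sum_{v\ne1}h_{v,t}$ is less than the cost of holding one finished unit. If $p_t\ge H_t$ for all $t$, we may take $\kappa=2$, and Theorem \ref{main} gives the ratio $1+\epsilon$ with work
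$$
(2nT\lambda/\epsilon)^{O(1/\epsilon^2)} .
$$
Any fixed bound on $H_t/p_t$ changes only the constant in the exponent. The exponent does not depend on the number of facilities or on the lead times. We know of no earlier approximation scheme for such capacitated systems, even for independent demands.

\subsection{Example 3}

The $N$ vertices of a random bipartite graph arrive one at a time. Each reveals its side, its weight in $[1,\lambda]$, and its edges to earlier vertices. The joint law is arbitrary and can be simulated. We must decide on arrival whether to put the vertex in a vertex cover.

Let $X_j=1$ mean that a left vertex is outside the cover, or that a right vertex is inside it. The constraints are $0\le X_j\le1$, and $X_i\le X_j$ for every edge with left end $i$ and right end $j$. Take $I_j=\{j\}$, let $h_j=p_j$ be the weight of $j$, and let $D_j$ be $1$ on the left and $0$ on the right. For integer $X$, the cost \eqref{cost} is then the weight of the cover. A partial solution can be completed by putting all later vertices in the cover, so Assumption \ref{A} holds with $\kappa=1$.

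Theorem \ref{integer} gives a cover whose expected weight is at most $1+\epsilon$ times that of the best online policy, with work $(2N\lambda/\epsilon)^{O(1/\epsilon^2)}$. Taking all of one side is admissible, so $\OPT$ is at most half of the expected total weight. Consequently, the complement of our cover is an independent set whose expected weight is at least $1-\epsilon$ times the best achievable online. The guarantee for online independent sets in \cite{CCG} is additive and assumes bounded degrees, with work per decision independent of $N$. Ours is multiplicative and allows all degrees, with work polynomial in $N$.

\end{document}
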